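\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\Wb}{\overline{\mathcal W}{}}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\su}{\mathsf u}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfd}{\mathsf d}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\CC}{\mathrm{CC}}
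\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Dbar}{\overline D}
\newcommand{\zz}{(\!(z^{-1})\!)}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

\title{Category $\cO$ and the Mirkovi\'c--Vilonen basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows that, in simply-laced type, characteristic cycles of modules over truncated shifted Yangians give the expansion of the dual canonical basis of $\C[N]$ in the Mirkovi\'c--Vilonen basis. This was conjectured by Leroux-Lapierre, who proved it after passing to equivariant multiplicities. The main step is to show that the characteristic cycle takes a fusion product of highest weight modules to the Beilinson--Drinfeld fusion of cycles. It follows that the transition matrix has non-negative integer entries and that the top-dimensional characteristic cycle map is an isomorphism over $\Z$. We then deduce that every cluster monomial of $\C[N]$ belongs to the Mirkovi\'c--Vilonen basis, which proves a conjecture of Anderson and Kogan in types $A$, $D$ and $E$.
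\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Two bases of $\C[N]$}

Let $N$ be a maximal unipotent subgroup of a simple, simply-laced complex group. We compare two biperfect bases of its coordinate ring:
\begin{enumerate}
\item the dual canonical basis $\{d_L\}$, which by \cite{VV} is given by the simple modules $L$ over KLR algebras;
\item the Mirkovi\'c--Vilonen (MV) basis $\{b_Z\}$ of \cite{BKK}, which is given by the stable MV cycles $Z$ in the affine Grassmannian.
\end{enumerate}
These bases have the same crystal \cite{BK}, but they differ in general \cite[\S1.5]{BKK}. Triangularity results for bases of this kind are found in \cite{BK,Bau}. They give no information on the signs of the coefficients.

The ring $\C[N]$ is also a cluster algebra \cite{BFZ,GLS}, and its cluster monomials lie in the dual canonical basis \cite{KKKO}. Anderson and Kogan conjectured that they lie in the MV basis as well; see \cite[Conjecture~5.1]{AK} for type $A$ and \cite[Conjecture~6.6]{Kam} in general. This was known for $\mathrm{SL}_n$ with $n\leq4$ (see \cite{BDK}), and for the clusters attached to reduced words that satisfy a combinatorial condition \cite[Proposition~7.2]{BGL}.

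\subsection{Category $\cO$ and characteristic cycles}

Truncated shifted Yangians are connected to both bases. Their category $\cO$, written $\cO^\lambda_\mu(\bR)$, has a quotient functor $\Theta_\cyc$ onto modules over a cyclotomic KLR algebra \cite{KTWWY,KWWY}. They also quantize affine Grassmannian slices, and Leroux-Lapierre \cite{LL} used this to attach to each object a characteristic cycle, which is a sum of MV cycles with non-negative integer multiplicities. An object $M$ therefore determines two elements of $\C[N]$: an element $\sfd(M)$ through KLR algebras and an element $\sfb(M)$ through MV cycles.

The main theorem of \cite{LL} states that $\Dbar(\sfb(M))=\Dbar(\sfd(M))$. Here $\Dbar:\C[N]\to\C(\mathfrak h)$ is the map of \cite{BKK} that sends $b_Z$ to an equivariant multiplicity of $Z$. This map has a kernel as soon as the number of positive roots exceeds twice the rank. The equality $\sfb(M)=\sfd(M)$ is conjectured in \cite[\S\S2.3, 6.1]{LL}, and we prove it here.

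\subsection{Comparison through fusion}

From two highest weight modules $M'$ and $M''$ we construct a third one, $M'*M''$, on which both $\sfd$ and $\sfb$ are multiplicative. The theorem of \cite{LL} shows that $\sfb=\sfd$ on the modules corresponding to flag minors, because these lie in weight spaces of dimension one. Flag minors generate the function field of $N$, and the general case follows.

The module $M'*M''$ is the limit at $z=0$ of a family in which the spectral parameters of $M'$ are shifted by $z$. This is a version of Hernandez's fusion product \cite{Her}, which is built from the deformed Drinfeld coproduct (see \cite{GTL} for Yangians). The multiplicativity of $\sfd$ is not new. It is proved for tensor products by Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes \cite{KLLPW}, who also study the modules attached to flag minors under the name of chamber modules. We do not use their results, and include the short argument that we need.

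The new ingredient is the multiplicativity of $\sfb$. We give $z$ degree one, so that it survives in the classical limit. That limit is identified with the Beilinson--Drinfeld family by means of the factorization property of zastava spaces \cite{FM,BFN}. The product formula of \cite{BKK} then applies.

\subsection{Outline of the paper}

{\it Section \ref{sec:bases}} gives two lemmas on perfect bases and rewrites the product of MV cycles in a convenient form. {\it Section \ref{sec:yangians}} states the results on truncated shifted Yangians that we use. {\it Section \ref{sec:fusion}} constructs the fusion product and computes its characteristic cycle (Theorem \ref{thm:fusion}). {\it Section \ref{sec:main}} proves the main theorem and its consequences. The appendix contains a lemma on filtered modules.

Our main result is the following.

\begin{theorem*}[Theorem \ref{thm:main}]
For every dominant $\lambda$, every $\mu\leq\lambda$ and every integral set of parameters $\bR$ of level $\lambda$, the diagram
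\[
\begin{tikzcd}[column sep=2.5em,row sep=1.5em]
\mathrm H_\tp\big((\Wb^\lambda_\mu)_-\big)\arrow[dr,"\psi_\lambda"'] & K_0(\cO^\lambda_\mu(\bR))\arrow[l,"\CC"']\arrow[r,"\Theta_\cyc"] & K_0(R^\lambda_{\lambda-\mu}\text{-}\mathrm{mod})\arrow[dl,"\gamma"]\\
&\C[N]_{-(\lambda-\mu)}&
\end{tikzcd}
\]
commutes.
\end{theorem*}

It has three consequences, proved in Corollary \ref{cor:positive} and Theorem \ref{thm:cluster}.
\begin{enumerate}
\item Each dual canonical basis element is a $\Z_{\geq0}$-linear combination of MV basis elements.
\item The top-dimensional characteristic cycle map is always an isomorphism over $\Z$. In \cite[\S4.7]{LL} this is obtained over $\C$ when the character map is injective.
\item Every cluster monomial belongs to the MV basis, and every MV basis element has a non-negative Laurent expansion in every cluster.
\end{enumerate}

\subsection{Lie-theoretic notation}

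Let $\mathfrak g$ be simple and simply-laced, with Dynkin diagram $I$. As in \cite{LL}, the vertices are split into even and odd ones and the edges are oriented. We write $i\to j$ for an arrow and $i\sim j$ for an edge.

Let $G$ be the adjoint group, $T$ a maximal torus, and $U_+$ and $U=U_-$ the unipotent radicals of two opposite Borel subgroups containing $T$. Let $y_i:\mathbb G_a\to U$ be the root subgroup for $-\alpha_i$, and let $\chi_i:U\to\mathbb G_a$ be the homomorphism with $\chi_i(y_j(c))=\delta_{ij}c$.

The group $N$ is a maximal unipotent subgroup of the simply connected dual group $G^\vee$. We identify roots with coroots. Coweights of $G$ are weights of $G^\vee$, and $Q_+$ is the positive root cone. The Chevalley generators $e_i$ of $\mathrm{Lie}\,N$ act on $\C[N]=\bigoplus_{\nu\in Q_+}\C[N]_{-\nu}$ on the left by derivations, and $\langle x,f\rangle=(xf)(1)$ is a perfect graded pairing between $U(\mathrm{Lie}\,N)$ and $\C[N]$. For $\lambda$ dominant, $V(\lambda)$ is the irreducible representation of $G^\vee$ with highest weight vector $v_\lambda$. The $N$-equivariant embedding $\psi_\lambda:V(\lambda)\to\C[N]$ is given by $\psi_\lambda(v)(n)=v_\lambda^*(nv)$.

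\section{Perfect bases and MV cycles}\label{sec:bases}

This section does not involve Yangians. Its main statement is Proposition \ref{prop:MVproduct}, which describes the product in the MV basis inside one affine scheme.

\subsection{Biperfect bases and flag minors}

For $0\neq f\in\C[N]$, put $\varepsilon_i(f)=\max\{n\;;\;e_i^nf\neq0\}$. A biperfect basis $B$ has the following properties \cite[\S2]{BKK}.
\begin{enumerate}
\item[(B1)] It consists of weight vectors, contains $1$, and contains a basis of $\psi_\lambda(V(\lambda))$ for every $\lambda$.
\item[(B2)] The divided power $e_i^{(n)}$ maps $\{b\in B\;;\;\varepsilon_i(b)=n\}$ injectively into $B$.
\end{enumerate}
By (B2), $\varepsilon_i(f)$ is the maximum of $\varepsilon_i(b)$ over the elements $b\in B$ occurring in $f$. The next lemma is well known (cf.~\cite{BK}).

\begin{lemma}\label{lem:triangular}
The transition matrix between two biperfect bases is unitriangular for a suitable ordering. The same is true of their restrictions to any $\psi_\lambda(V(\lambda)_\mu)$.
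\end{lemma}

\begin{proof}
Fix a sequence $i_1,i_2,\dots$ in which every vertex occurs infinitely often. For a weight vector $f=f_0\neq0$, define $a_k=\varepsilon_{i_k}(f_{k-1})$ and $f_k=e_{i_k}^{(a_k)}f_{k-1}$. The $f_k$ stabilize to a non-zero constant $c(f)$. By (B1) and (B2), each $b\in B$ has $c(b)=1$ and is determined by its string $(a_k)$. Moreover, the string of $f$ is the lexicographically largest string of an element of $B$ occurring in $f$, and that element has coefficient $c(f)$. It suffices to order both bases by their strings.
\end{proof}

The flag minors are the functions $\Delta_{w\varpi_j}=\psi_{\varpi_j}(v_{w\varpi_j})$. The extremal vectors are normalized by $e_i^{(n)}v_\zeta=v_{s_i\zeta}$ whenever $n=-\langle\zeta,\alpha_i\rangle\geq0$. For a reduced word $(i_1,\dots,i_\ell)$, put $w_k=s_{i_1}\cdots s_{i_k}$ and $\Delta_k=\Delta_{w_k\varpi_{i_k}}$. The following lemma removes the condition on the word from \cite[Proposition~7.2]{BGL}.

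\begin{lemma}\label{lem:minors}
Every monomial $m=\prod_k\Delta_k^{a_k}$ belongs to every biperfect basis $B$.
\end{lemma}

\begin{proof}
We use induction on $\ell$. Let $i=i_1$. Since $w_k^{-1}\alpha_i$ is negative, $n_k=-\langle w_k\varpi_{i_k},\alpha_i\rangle\geq0$, and $\varepsilon_i(\Delta_k)=n_k$. Put $n=\sum_ka_kn_k$. The Leibniz rule gives $\varepsilon_i(m)=n$ and
\[
e_i^{(n)}m=\textstyle\prod_{k\geq2}\Delta_{s_iw_k\varpi_{i_k}}^{a_k},
\]
which belongs to $B$ by induction.

We have $m\in\psi_\lambda(V(\lambda)_\mu)$, where $\lambda=\sum a_k\varpi_{i_k}$ and $\mu=\sum a_kw_k\varpi_{i_k}$. Since $\langle\mu,\alpha_i\rangle=-n$, the operator $e_i^n$ is injective on $V(\lambda)_\mu$. By (B1), every $b\in B$ occurring in $m$ therefore has $\varepsilon_i(b)\geq n$, and hence $\varepsilon_i(b)=n$. By (B2), $e_i^{(n)}$ sends these elements to distinct elements of $B$. So there is only one of them, and its coefficient is $1$.
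\end{proof}

For a reduced word of the longest element, $(\Delta_1,\dots,\Delta_\ell)$ is a cluster of a cluster algebra structure on $\C[N]$ in which frozen variables are not inverted \cite{BFZ,GLS}. The Laurent phenomenon gives
\begin{equation}\label{eq:laurent}
\C[N]\subset\C[x_1^{\pm1},\dots,x_\ell^{\pm1}]\quad\text{for every cluster }(x_1,\dots,x_\ell).
\end{equation}

\subsection{The MV basis}

Let $\Gr=G(\!(t)\!)/G[[t]]$, with points $L_\mu$, Schubert varieties $\overline{\Gr^\lambda}$ and semi-infinite orbits $S^\mu_\pm=U_\pm(\!(t)\!)L_\mu$. The stable MV cycles of weight $\nu\in Q_+$ are the irreducible components $Z$ of $\overline{S^0_+\cap S_-^{-\nu}}$. They have dimension $\mathrm{ht}\,\nu$, and each is preserved by the connected group $T[[t]]$. They index the MV basis $\{b_Z\}$ of $\C[N]_{-\nu}$, and $b_Z\in\psi_\lambda(V(\lambda))$ exactly when $t^\lambda Z\subset\overline{\Gr^\lambda}$.

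Consider the Beilinson--Drinfeld Grassmannian over $\mathbb A^1=\Spec\C[z]$ for the two points $t=z$ and $t=0$. Its restriction to $\Gm$ is $\Gr\times\Gr\times\Gm$, and its fibre at $0$ is $\Gr$.

\begin{theorem}[{\cite[Theorem~1.3(iii) and \S7]{BKK}}]\label{thm:BKK}
Write $b_{Z_1}b_{Z_2}=\sum_Zc^Z_{Z_1Z_2}b_Z$. Then $c^Z_{Z_1Z_2}$ is the multiplicity of $Z$ in the fibre at $z=0$ of the closure of $Z_1\times Z_2\times\Gm$. In particular, it is a non-negative integer.
\end{theorem}

\subsection{Gluing principal parts}

Let $X=U_1[[t^{-1}]]$ be the affine scheme of power series in $t^{-1}$ with values in $U$ and constant term $1$. Each point of $S^0_-=\Gr_U$ has a unique representative in $X$ that is polynomial in $t^{-1}$. Closed subschemes of finite type of $\Gr_U$ are thus closed in $X$. For a stable MV cycle $Z$ of weight $\nu$, we put
\[
Z^\circ=t^\nu Z\cap S^0_-\subset X.
\]
It is open and dense in $t^\nu Z$.

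\begin{lemma}\label{lem:glue}
Let $\Lambda$ be a commutative $\C$-algebra, and let $\Pi',\Pi''\in\Lambda[t]$ be monic polynomials generating the unit ideal. Put $K=\Lambda[t,1/\Pi'\Pi'']\subset\Lambda(\!(t^{-1})\!)$. For $g',g''\in U(K)$ there is a unique $g\in U(K)\cap X(\Lambda)$ with
\[
g\in g'\,U(\Lambda[t,1/\Pi''])\qquad\text{and}\qquad g\in g''\,U(\Lambda[t,1/\Pi']).
\]
We write $g=g'\sqcup g''$. This operation commutes with ring homomorphisms.
\end{lemma}

\begin{proof}
For $\mathbb G_a$ in place of $U$, this is the partial fraction decomposition. The general case follows by induction along a central series of $U$ with quotients $\mathbb G_a$. The last assertion follows from uniqueness.
\end{proof}

Taking $\Pi'=t-z$ and $\Pi''=t$, we obtain a morphism
\[
\Gamma:\Gr_U\times\Gr_U\times\Gm\to X\times\Gm,\qquad(n',n'',z)\mapsto\big(n'(t-z)\sqcup n''(t),\,z\big).
\]

\begin{proposition}\label{prop:MVproduct}
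The restriction of $\Gamma$ to any closed subscheme of finite type is a closed embedding. Let $Z_1,Z_2,Z$ be stable MV cycles of weights $\nu_1,\nu_2,\nu_1+\nu_2$, and let $C$ be the closure of $\Gamma(Z_1^\circ\times Z_2^\circ\times\Gm)$ in $X\times\mathbb A^1$. Then $c^Z_{Z_1Z_2}$ is the multiplicity of $Z^\circ$ in the fibre of $C$ at $z=0$.
\end{proposition}

\begin{proof}
Choosing representatives equal to $1$ at $t=\infty$ identifies the Beilinson--Drinfeld Grassmannian of $U$ with the union over $k$ of the closed subschemes
\[
\{(n,z)\;;\;t^k(t-z)^k\log n\text{ is polynomial in }t\}\subset X\times\mathbb A^1.
\]
Over $\Gm$, the map $\Gamma$ is its factorization isomorphism. This proves the first assertion.

Left multiplication by $(t-z)^{\nu_1}t^{\nu_2}$ is an automorphism of the Beilinson--Drinfeld Grassmannian of $G$. Since MV cycles are $T[[t]]$-stable, it replaces $Z_1,Z_2,Z$ in Theorem \ref{thm:BKK} by $t^{\nu_1}Z_1$, $t^{\nu_2}Z_2$, $t^{\nu_1+\nu_2}Z$. As $G/U$ is quasi-affine, the Beilinson--Drinfeld Grassmannian of $U$ is locally closed in that of $G$ (cf.~\cite[\S1.2]{Zhu}). It contains the generic points of the translated family and of $t^{\nu_1+\nu_2}Z$, so the multiplicity can be computed there.
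\end{proof}

\begin{example}
Let $\mathfrak g=\mathfrak{sl}_3$, $Z_1^\circ=\{y_1(a/t)\}$ and $Z_2^\circ=\{y_2(b/t)\}$. Then
\[
y_1\big(\tfrac a{t-z}\big)\sqcup y_2\big(\tfrac bt\big)=
\begin{pmatrix}1&0&0\\ a/(t-z)&1&0\\ c/t&b/t&1\end{pmatrix},\qquad c=-\frac{ab}z.
\]
Thus $C$ is the quadric $zc+ab=0$. Its special fibre consists of two planes, which correspond to the two terms of the exchange relation of $\C[N]$.
\end{example}

\section{Truncated shifted Yangians}\label{sec:yangians}

This section fixes conventions, describes generic points of slices (Lemma \ref{lem:generic}), and defines the maps $\sfb$ and $\sfd$. We fix $\lambda=\sum\lambda_i\varpi_i$ dominant and $\mu$ with $\nu=\lambda-\mu=\sum m_i\alpha_i\in Q_+$, and we put $d=\sum m_i$.

\subsection{Difference operators}

The shifted Yangian $Y_\mu$, normalized by $\hbar=2$ as in \cite[\S4.1]{LL}, has generators $E_{i,r}$, $F_{i,r}$ for $r\geq1$, and $H_{i,p}$. We write $F_i(u)=\sum F_{i,r}u^{-r}$ and $H_i(u)=\sum H_{i,p}u^{-p}$. There is a triangular decomposition $Y_\mu=Y^-\otimes Y^=\otimes Y^+$ with PBW variables $F_{\beta,r}$, $H_{i,p}$, $E_{\beta,r}$, where $\beta$ is a positive root and $p>-\langle\alpha_i,\mu\rangle$. We use the algebra filtration $Y_\mu^{\leq k}$ spanned by the PBW monomials of degree at most $k$, where
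\[
\deg F_{\beta,r}=r,\qquad\deg H_{i,p}=\langle\alpha_i,\mu\rangle+p,\qquad\deg E_{\beta,r}=\langle\beta,\mu\rangle+r.
\]
The first two kinds of variables have positive degree.

Let $\cD_\nu$ be the algebra generated by $w_{i,k}$ and $\su_{i,k}^{\pm1}$ for $1\leq k\leq m_i$, and by the inverses of $w_{i,k}-w_{i,l}+2n$ for $k\neq l$ and $n\in\Z$. Here $\su_{i,k}w_{i,k}=(w_{i,k}+2)\su_{i,k}$, and all other pairs of the $w$'s and $\su$'s commute. We filter $\cD_\nu$ by
\[
\deg w_{i,k}=1,\qquad\deg\su_{i,k}=\kappa_i:=m_i-\textstyle\sum_{i\to j}m_j.
\]
Then $\gr\cD_\nu=\C[w,\su^{\pm1}][(w_{i,k}-w_{i,l})^{-1}]$ is a commutative domain.

A set of parameters $\bR=(R_i)$ of level $\lambda$ consists of multisets of complex numbers with $|R_i|=\lambda_i$. It is integral if each $R_i$ consists of integers of the parity of $i$. Put $p_i(u)=\prod_{c\in R_i}(u-c)$ and $A_i(u)=\prod_k(u-w_{i,k})$. For a polynomial $\phi(x)$, put
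\begin{align*}
E_i[\phi]&=-\sum_k\phi(w_{i,k})\,p_i(w_{i,k})\frac{\prod_{j\to i}A_j(w_{i,k}-1)}{\prod_{l\neq k}(w_{i,k}-w_{i,l})}\,\su_{i,k}^{-1},\\
F_i[\phi]&=\sum_k\phi(w_{i,k}+2)\frac{\prod_{i\to j}A_j(w_{i,k}+1)}{\prod_{l\neq k}(w_{i,k}-w_{i,l})}\,\su_{i,k}.
\end{align*}
By \cite[Appendix~B]{BFN}, there is a homomorphism $Y_\mu\to\cD_\nu$ given by
\begin{equation}\label{eq:GKLO}
E_{i,r}\mapsto E_i[x^{r-1}],\qquad F_{i,r}\mapsto F_i[x^{r-1}],\qquad H_i(u)\mapsto p_i(u)\frac{\prod_{j\sim i}A_j(u-1)}{A_i(u)A_i(u-2)}.
\end{equation}
It is filtered, because the generators have the correct degrees and $\gr\cD_\nu$ is commutative. Its image is the truncated shifted Yangian $Y^\lambda_\mu(\bR)$, which we equip with the quotient filtration. The coefficients of the $A_i(u)$ generate the image of $Y^=$. Two features of the formulas will be needed: the restriction of \eqref{eq:GKLO} to $Y^-$ does not involve $\bR$, and
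\begin{equation}\label{eq:FA}
F_i(u)A_i(u)\text{ is a polynomial in }u.
\end{equation}

We also allow some of the parameters to have the form $c+z$, with $z$ a central variable of degree one. For such a set $\bR(z)$, the algebra $Y^\lambda_\mu(\bR(z))$ is the image of $Y_\mu[z]\to\cD_\nu[z]$, again with the quotient filtration.

\subsection{Generalized affine Grassmannian slices}

Let $\cW_\mu$ be the scheme of products $g=n_+\,h\,t^\mu\,n$ with $n_+\in U_{+,1}[[t^{-1}]]$, $h\in T_1[[t^{-1}]]$ and $n\in X$. The slice $\Wb^\lambda_\mu=\cW_\mu\cap\overline{G[t]t^\lambda G[t]}$ is an irreducible affine variety of dimension $2d$ \cite{BFN}.

\begin{theorem}\label{thm:quant}\leavevmode
\begin{enumerate}
\item {\rm\cite[Theorem~5.15]{FKPRW}} There is an isomorphism $\gr Y_\mu\simeq\C[\cW_\mu]$ identifying $\gr Y^+$, $\gr Y^=$, $\gr Y^-$ with the functions of $n_+$, $h$, $n$ respectively. The symbols of $F_i(t)$ and $H_i(t)$ are $\chi_i(n)$ and $\alpha_i(ht^\mu)$.
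\item {\rm\cite[Theorem~4.7]{KPW}} It induces $\gr Y^\lambda_\mu(\bR)\simeq\C[\Wb^\lambda_\mu]$.
\item {\rm\cite[Theorem~A(b)]{Wee}} For $Y_z=Y^\lambda_\mu(\bR(z))$, we have $Y_z/zY_z=Y^\lambda_\mu(\bR(0))$ and $\gr Y_z/z\gr Y_z=\C[\Wb^\lambda_\mu]$.
\end{enumerate}
\end{theorem}

To be precise about (3), the cited theorem identifies the Rees algebra of the truncation with formal parameters with the flavour-deformed quantized Coulomb branch. This algebra is free over the polynomial ring in $\hbar$ and the parameters. Its fibre at the origin is $\C[\Wb^\lambda_\mu]$, and its embedding in difference operators remains injective when the parameters are specialized. Statement (3) follows by base change.

In $\gr\cD_\nu$, the symbols of the currents are $A_i(t)=\prod_k(t-w_{i,k})$ and
\begin{equation}\label{eq:residues}
\chi_i(n)=\sum_k\frac{c_{i,k}}{t-w_{i,k}},\qquad c_{i,k}=\frac{\prod_{i\to j}A_j(w_{i,k})}{\prod_{l\neq k}(w_{i,k}-w_{i,l})}\,\su_{i,k}.
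\end{equation}
Thus all $w_{i,k}$ and $\su_{i,k}$ are algebraic over the image of $\C[\Wb^\lambda_\mu]$. Since this ring is a domain of dimension $2d$,
\begin{equation}\label{eq:strict}
\gr Y^\lambda_\mu(\bR)\to\gr\cD_\nu\text{ is injective.}
\end{equation}

Let $V_j$ be the irreducible representation of $\mathfrak g$ with lowest weight $-\varpi_j$, and let $\xi_j\in V_j^*$ be the coefficient of the lowest weight vector. By \eqref{eq:GKLO} and Theorem \ref{thm:quant}(1), the symbol of $A_j(t)$ is $t^{m_j}h^{-\varpi_j}$. Hence, on $\Wb^\lambda_\mu$,
\begin{equation}\label{eq:zastava}
A_j(t)\,\xi_j(nv)=t^{\langle\varpi_j,\lambda\rangle}\xi_j(gv)\quad\text{is polynomial in $t$ for all }v\in V_j.
\end{equation}
These are the Pl\"ucker equations of the zastava space.

\begin{lemma}\label{lem:generic}
Let $g=n_+ht^\mu n$ be a $\Lambda$-point of $\Wb^\lambda_\mu$, and let $\Pi=\prod_jA_j(t)$.
\begin{enumerate}
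\item We have $n\in U(\Lambda[t,1/\Pi])$.
\item Suppose that $\Lambda$ is a field and that $w\in\Lambda$ is a root of $A_i$ and a simple root of $\Pi$. Let $\cO_w$ be the local ring of $\Lambda[t]$ at $w$. Then $n\in y_i\big(\tfrac c{t-w}\big)U(\cO_w)$, where $c$ is the residue of $\chi_i(n)$ at $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orbits of unipotent groups on affine varieties are closed, so in characteristic zero an orbit map with trivial stabilizer is a closed embedding. The stabilizer of $(\xi_j)_{j\in I}$ in $U$ is trivial. The functions $n\mapsto\xi_j(nv)$ therefore generate $\C[U]$, and (1) follows from \eqref{eq:zastava}.

The function $\chi_i(n)$ has the form $\xi_i(nv)$, so it has at most a simple pole at $w$. Write $n=y_i(\chi_i(n))\,n_1$ with $n_1\in\ker\chi_i$. The stabilizer of $(\xi_j)_{j\neq i}$ in $U$ is $y_i(\mathbb G_a)$. It follows that $\xi_j(n_1v)=\xi_j(nv)$ is regular at $w$ for $j\neq i$, and that these functions generate $\C[\ker\chi_i]$. So $n_1\in U(\cO_w)$, which proves (2).
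\end{proof}

The repelling set $(\Wb^\lambda_\mu)_-$ consists of the points of the form $t^\mu n$. The map $g\mapsto gL_0$ identifies it with $\overline{\Gr^\lambda}\cap S^\mu_-$ \cite[Theorem~3.1]{Kry}. We regard it as a subvariety of $X$ through $t^\mu n\mapsto n$. It has dimension at most $d$, and its $d$-dimensional components are the $Z^\circ$ with $Z$ of weight $\nu$ and $t^\lambda Z\subset\overline{\Gr^\lambda}$.

\subsection{Two maps to $\C[N]$}

Let $\bR$ be integral. Objects of the category $\cO^\lambda_\mu(\bR)$ of \cite[\S4.6]{LL} have finite length and finite-dimensional weight spaces. A \emph{highest weight module} is a $Y^\lambda_\mu(\bR)$-module generated by a vector $v\neq0$ that is killed by all $E_{i,r}$ and is an eigenvector for all $H_{i,p}$. Such modules lie in $\cO^\lambda_\mu(\bR)$, and all simple objects are of this kind.

For a good filtration on an object $M$, the module $\gr M$ is supported on $(\Wb^\lambda_\mu)_-$. Its multiplicity $n_Z(M)$ along $Z^\circ$ is independent of the filtration and additive in $M$; see \cite[\S3]{LL}. (Good filtrations on $M$ are bounded below by the PBW theorem, so the usual arguments apply.) These multiplicities define the characteristic cycle $\CC(M)$, and we put
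\[
\sfb(M)=\psi_\lambda(\CC(M))=\textstyle\sum_Zn_Z(M)\,b_Z.
\]
For a highest weight module we use the filtration $M^{\leq k}=Y_\mu^{\leq k}v$, which equals $(Y^-)^{\leq k}v$ by the PBW theorem. Then $\gr M$ is the coordinate ring of a closed subscheme $Z(M)\subset\Wb^\lambda_\mu$. On $Z(M)$ we have $n_+=1$, $h=1$ and $A_j(t)=t^{m_j}$, scheme-theoretically. By Lemma \ref{lem:generic}(1), $Z(M)$ is a closed subscheme of $\Gr_U\subset X$, and $n_Z(M)=\mult_{Z^\circ}Z(M)$.

Let $\Theta_\cyc$ be the exact functor of \cite[\S5.5]{LL} to modules over the cyclotomic KLR algebra $R^\lambda_\nu$. Let $\gamma$ send the class of a KLR module to the corresponding element of $\C[N]$, and put
\[
\sfd(M)=\gamma([\Theta_\cyc M]).
\]
For multisets $\bS=(S_i)$ with $|S_i|=m_i$, let $W_\bS(M)$ be the generalized eigenspace of $M$ on which each $A_i(u)$ has eigenvalue $\prod_{s\in S_i}(u-s)$.

\begin{theorem}\label{thm:known}
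Let $M$ be an object of $\cO^\lambda_\mu(\bR)$.
\begin{enumerate}
\item {\rm\cite{KTWWY}; see \cite[\S5.5]{LL}.} Suppose that $\alpha_{i_1}+\dots+\alpha_{i_d}=\nu$. Let $s_1<\dots<s_d$ be integers smaller than all elements of $\bR$, with $s_k$ of the parity of $i_k$, and let $S_i=\{s_k\;;\;i_k=i\}$. Then $\langle e_{i_d}\cdots e_{i_1},\sfd(M)\rangle=\dim W_\bS(M)$.
\item {\rm\cite{KWWY,KK,VV}; see \cite[\S\S5.2, 5.5]{LL}.} The map $\sfd$ is a bijection from the simple objects of Gelfand--Kirillov dimension $d$ to the dual canonical basis of $\psi_\lambda(V(\lambda)_\mu)$. The other simple objects have smaller dimension, and both $\sfd$ and $\sfb$ vanish on them.
\item {\rm\cite[\S6.1]{LL}.} We have $\Dbar(\sfb(M))=\Dbar(\sfd(M))$, where
\[
\Dbar(f)=\sum_{(i_1,\dots,i_d)}\langle e_{i_1}\cdots e_{i_d},f\rangle\prod_{k=1}^d\frac{-1}{\alpha_{i_k}+\dots+\alpha_{i_d}}.
\]
\end{enumerate}
\end{theorem}

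In particular, part (2) shows that
\begin{equation}\label{eq:kernel}
x\in\C\otimes K_0(\cO^\lambda_\mu(\bR))\text{ and }\sfd(x)=0\quad\Longrightarrow\quad\sfb(x)=0.
\end{equation}

\section{Fusion of highest weight modules}\label{sec:fusion}

The goal of this section is the following theorem. We fix two sets of data $(\lambda',\mu',\bR')$ and $(\lambda'',\mu'',\bR'')$, with $\bR'$ and $\bR''$ integral. Objects attached to them carry one or two primes. We put $\lambda=\lambda'+\lambda''$, $\mu=\mu'+\mu''$ and $\bR=\bR'\cup\bR''$.

\begin{theorem}\label{thm:fusion}
Let $M'$ and $M''$ be highest weight modules over $Y'=Y^{\lambda'}_{\mu'}(\bR')$ and $Y''=Y^{\lambda''}_{\mu''}(\bR'')$. There is a highest weight module $M'*M''$ over $Y^\lambda_\mu(\bR)$ such that
\[
\sfd(M'*M'')=\sfd(M')\,\sfd(M'')\qquad\text{and}\qquad\sfb(M'*M'')=\sfb(M')\,\sfb(M'').
\]
\end{theorem}

\subsection{Factorization}

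Let $Y_z=Y^\lambda_\mu((\bR'+z)\cup\bR'')$, so that $p_i(u)=p_i'(u-z)p''_i(u)$. Split the variables of $\cD_\nu$ at the vertex $i$ into $m_i'$ primed and $m_i''$ doubly primed ones. Define a $\C[z]$-algebra homomorphism $\sigma:\cD_\nu[z]\to(\cD_{\nu'}\otimes\cD_{\nu''})\zz$ by
\[
w'_{i,k}\mapsto w'_{i,k}+z,\qquad w''_{i,k}\mapsto w''_{i,k},\qquad\su'_{i,k}\mapsto z^{\kappa_i''}\su'_{i,k},\qquad\su''_{i,k}\mapsto z^{\kappa_i'}\su''_{i,k}.
\]
Denominators that involve both groups of variables are expanded in $z^{-1}$.

For a filtered vector space $B$, we say that $\sum_nq_nz^n\in B\zz$ has degree at most $k$ if $q_n\in B^{\leq k-n}$ for all $n$. Since $\kappa_i=\kappa_i'+\kappa_i''$, the map $\sigma$ does not increase degrees.

\begin{proposition}\label{prop:sigma}
The map $\sigma$ restricts to a homomorphism $Y_z\to(Y'\otimes Y'')\zz$ that does not increase degrees.
\end{proposition}

\begin{proof}
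Put
\[
\theta_i(x)=\frac{\prod_{i\to j}A_j(x-1)}{A_i(x-2)},\qquad\eta_i(x)=p_i(x)\frac{\prod_{j\to i}A_j(x-1)}{A_i(x)}.
\]
Splitting the sums that define $F_i[\phi]$ and $E_i[\phi]$ gives
\begin{equation}\label{eq:sigma}
\begin{aligned}
\sigma(A_i(u))&=A_i'(u-z)\,A_i''(u),\\
\sigma(F_i[\phi])&=F_i'\big[z^{\kappa_i''}\phi(x+z)\theta_i''(x+z)\big]+F_i''\big[z^{\kappa_i'}\phi(x)\theta_i'(x-z)\big],\\
\sigma(E_i[\phi])&=E_i'\big[z^{-\kappa_i''}\phi(x+z)\eta_i''(x+z)\big]+E_i''\big[z^{-\kappa_i'}\phi(x)\eta_i'(x-z)\big].
\end{aligned}
\end{equation}
Each bracket is a Laurent series in $z^{-1}$. Its coefficients are polynomials in $x$ and in the coefficients of the $A_j$ of the other tensor factor. So the right-hand sides lie in $(Y'\otimes Y'')\zz$. By \eqref{eq:strict}, the filtration of $Y'\otimes Y''$ is induced from that of $\cD_{\nu'}\otimes\cD_{\nu''}$, and this gives the assertion on degrees.
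\end{proof}

\subsection{The classical limit}

Let $\Lambda=\C[\Wb^{\lambda'}_{\mu'}\times\Wb^{\lambda''}_{\mu''}]\zz$. Taking symbols in Proposition \ref{prop:sigma} gives a homomorphism $\C[X]=\gr Y^-\to\Lambda$, that is, a point $n\in X(\Lambda)$. The two slices give two more points $n',n''\in X(\Lambda)$.

Put $\Pi'=\prod_jA_j'(t-z)$ and $\Pi''=\prod_jA_j''(t)$. Their resultant is a polynomial in $z$ with leading coefficient $\pm1$, so they generate the unit ideal of $\Lambda[t]$. As $G$ is adjoint, we can define $\tau'\in T(\Lambda[t,1/\Pi'])$ and $\tau''\in T(\Lambda[t,1/\Pi''])$ by
\[
\alpha_i(\tau')^{-1}=z^{\kappa'_i}\frac{\prod_{i\to j}A'_j(t-z)}{A'_i(t-z)},\qquad\alpha_i(\tau'')^{-1}=z^{\kappa''_i}\frac{\prod_{i\to j}A''_j(t)}{A''_i(t)}.
\]

\begin{proposition}\label{prop:limit}
We have $n=\big(\tau''\,n'(t-z)\,\tau''^{-1}\big)\sqcup\big(\tau'\,n''(t)\,\tau'^{-1}\big)$.
\end{proposition}

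\begin{proof}
The right-hand side is defined by Lemma \ref{lem:generic}(1); call it $\tilde n$. By \eqref{eq:strict}, $\Lambda$ embeds in the fraction field $\Bbbk$ of $(\gr\cD_{\nu'}\otimes\gr\cD_{\nu''})\zz$. It suffices to compare $n$ and $\tilde n$ over $\Bbbk$. There the roots $w'_{i,k}+z$ and $w''_{i,k}$ of $\Pi'\Pi''$ are pairwise distinct.

Consider the composition of $\gr Y^\lambda_\mu(\bR)\to\gr\cD_\nu$ with the map $\gr\cD_\nu\to\Bbbk$ induced by $\sigma$. It is a $\Bbbk$-point of $\Wb^\lambda_\mu$ with $A_i(t)=A_i'(t-z)A''_i(t)$. Its component in $X$ is $n$, because the restriction of \eqref{eq:GKLO} to $Y^-$ does not involve the parameters. By Lemma \ref{lem:generic}(1), $n$ is a rational function of $t$, regular away from the roots of $\Pi'\Pi''$. The same holds for $\tilde n$.

Let $w=w'_{i,k}+z$. By \eqref{eq:residues}, the residue of $\chi_i(n)$ at $w$ is $c=c'_{i,k}\,\alpha_i(\tau''(w))^{-1}$. Lemma \ref{lem:generic}(2) gives $n\in y_i(c/(t-w))U(\cO_w)$. The same lemma gives $n'(t-z)\in y_i(c'_{i,k}/(t-w))U(\cO_w)$. Since $\tau''\in T(\cO_w)$, conjugation by $\tau''$ turns this coset into $y_i(c/(t-w))U(\cO_w)$. So $n^{-1}\tilde n$ is regular at $w$. The roots $w''_{i,k}$ are treated in the same way.

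Thus $n^{-1}\tilde n$ is regular on $\mathbb A^1$ and equal to $1$ at infinity, so it equals $1$.
\end{proof}

\subsection{A family of modules}

Let $v'$ and $v''$ be the highest weight vectors of $M'$ and $M''$. We grade $M'\otimes M''$ by the depth $\beta\in Q_+$ below the highest weight. Through $\sigma$, the algebra $Y_z$ acts on
\[
V=\textstyle\bigoplus_\beta(M'\otimes M'')_\beta\zz.
\]
With $\deg z=1$, this is a filtered module. Each $(M'\otimes M'')_\beta$ is finite-dimensional, so
\[
\gr V=\C[Z(M')\times Z(M'')\times\Gm].
\]
Let $v=v'\otimes v''$, and define
\[
\cM=Y_zv\subset V,\qquad\cM^{\leq k}=Y_z^{\leq k}v,\qquad\cF=\gr\cM,\qquad M'*M''=\cM/z\cM.
\]

By \eqref{eq:sigma}, the $E_{i,r}$ kill $v$, and $H_{i,p}$ acts on $v$ by a polynomial in $z$ of degree at most $\deg H_{i,p}$. Hence $\cM^{\leq k}=(Y^-[z])^{\leq k}v$, and $\cF$ is a graded quotient ring of $\C[X][z]$. Since $\cM_0=\C[z]v$, the quotient $M'*M''$ is non-zero. By Theorem \ref{thm:quant}(3), it is a highest weight module over $Y^\lambda_\mu(\bR)$.

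\begin{proposition}\label{prop:family}\leavevmode
\begin{enumerate}
\item The algebra $\cF$ is finitely generated, and $\Spec\cF/z\cF$ is supported on $(\Wb^\lambda_\mu)_-$.
\item Each $\cM_\beta$ is a free $\C[z]$-submodule of $(M'\otimes M'')_\beta\otimes\C(z)$ of rank $\dim(M'\otimes M'')_\beta$.
\item As a closed subscheme of $X\times\Gm$, we have
\[
\Spec\cF[z^{-1}]=\Gamma\big(\tau(Z(M')\times Z(M'')\times\Gm)\big).
\]
Here $\tau$ is an automorphism of $\Gr_U\times\Gr_U\times\Gm$ which acts on each fibre over $\Gm$ by an element of $T[[t]]\times T[[t]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{thm:quant}(3), $\cF/z\cF$ is a quotient of $\C[\Wb^\lambda_\mu]$. The symbols of the PBW variables $E_{\beta,r}$ and $H_{i,p}$ vanish in it, so it is supported on the repelling set. It is generated by finitely many $F_{\beta,r}$, and therefore has finite-dimensional weight spaces. The graded Nakayama lemma now shows that $\cF$ is a finitely generated algebra and that each $\cF_\beta$ is a finitely generated $\C[z]$-module. This proves (1). The filtration on $\cM$ is bounded below, so $\cM_\beta$ is finitely generated over $\C[z]$ too. It is torsion-free, hence free.

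By \eqref{eq:FA}, the restriction of $F'_i(u)$ to a weight space of $M'$ is a rational function of $u$. So $F_i'[\phi]$ acts there as the sum of the residues of $\phi(x)F'_i(x)$ at finitely many points that do not depend on $\phi$. Also, $\theta''_i(x)$ acts on each weight space of $M''$ by a rational function of $x$. The same statements hold with the two factors exchanged. By \eqref{eq:sigma}, the matrix entries of $\sigma(F_{i,r})$ on $V$ lie in $\C(z)$. Hence $\cM_\beta\subset(M'\otimes M'')_\beta\otimes\C(z)$. Homogeneous elements of $\cF_\beta$ that are independent over $\C[z]$ lift to independent elements of $\cM_\beta$, so
\begin{equation}\label{eq:ranks}
\rk\cF_\beta\leq\rk\cM_\beta\leq\dim(M'\otimes M'')_\beta.
\end{equation}

The inclusion $\cM\subset V$ is filtered, and so induces a map $\cF\to\gr V$. The composition $\C[X]\to\cF\to\gr V$ is the restriction of the point $n$ of Proposition \ref{prop:limit} to $Z(M')\times Z(M'')$. On this subscheme, $A_j'(t)=t^{m_j'}$ and $A''_j(t)=t^{m_j''}$. Therefore
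\[
\alpha_i(\tau'')=(t/z)^{\kappa_i''},\qquad\alpha_i(\tau')=((t-z)/z)^{\kappa_i'}.
\]
These are units at $t=z$ and at $t=0$ respectively, so $(\tau'',\tau')$ defines an automorphism $\tau$ as in (3). Since gluing commutes with ring homomorphisms, the map $\C[X][z^{\pm1}]\to\gr V$ is pullback by $\Gamma\circ\tau$. It is surjective by Proposition \ref{prop:MVproduct}.

Thus $\cF_\beta[z^{-1}]$ surjects onto $(\gr V)_\beta$, which is free of rank $\dim(M'\otimes M'')_\beta$ over $\C[z^{\pm1}]$. So both inequalities in \eqref{eq:ranks} are equalities, and (2) follows. The module $\cF_\beta[z^{-1}]$ is graded over $\C[z^{\pm1}]$, hence free. The surjection is then an isomorphism, which proves (3).
\end{proof}

\subsection{Characters and cycles of the fusion product}

\begin{proof}[Proof of Theorem \ref{thm:fusion}]
We begin with $\sfd$. Let $q$ be a polynomial in the coefficients of the $A_i(u)$. By \eqref{eq:sigma} and Proposition \ref{prop:family}(2), the eigenvalues of $q$ on $\cM_\beta$ are its values at the $(\bS'+z)\cup\bS''$ of depth $\beta$, with multiplicities $\dim W_{\bS'}(M')\dim W_{\bS''}(M'')$. Set $z=0$ in the characteristic polynomial. As $q$ is arbitrary, we get
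\[
\dim W_\bS(M'*M'')=\sum_{\bS=\bS'\cup\bS''}\dim W_{\bS'}(M')\,\dim W_{\bS''}(M'').
\]
Take $\bS$ as in Theorem \ref{thm:known}(1). Its entries are distinct, so the sum runs over the ways of splitting $(i_1,\dots,i_d)$ into two subsequences of weights $\nu'$ and $\nu''$. By that theorem and the Leibniz rule, the sum equals $\langle e_{i_d}\cdots e_{i_1},\sfd(M')\sfd(M'')\rangle$. This proves the first equality.

We turn to $\sfb$. Let $\cF^\flat$ be the quotient of $\cF$ by its $z$-power torsion. By Proposition \ref{prop:family}(1) and Lemma \ref{lem:specialize},
\[
[\gr(M'*M'')]=[\cF^\flat/z\cF^\flat]
\]
in the Grothendieck group of finitely generated $\cF/z\cF$-modules. All such modules have support of dimension at most $d$. So, for each stable MV cycle $Z$ of weight $\nu$, the length at the generic point of $Z^\circ$ is finite and additive on this group. Therefore
\[
n_Z(M'*M'')=\mult_{Z^\circ}(\cF^\flat/z\cF^\flat).
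\]

The scheme $\Spec\cF^\flat$ is the scheme-theoretic closure of $\Spec\cF[z^{-1}]$ in $X\times\mathbb A^1$. By Proposition \ref{prop:family}(3), it has dimension at most $d+1$. The automorphism $\tau$ preserves each $Z_1^\circ\times Z_2^\circ\times\Gm$. Hence the $(d+1)$-dimensional components of $\Spec\cF^\flat$ are the closures of the $\Gamma(Z_1^\circ\times Z_2^\circ\times\Gm)$, with multiplicities $n_{Z_1}(M')\,n_{Z_2}(M'')$.

Since $z$ is not a zero divisor in $\cF^\flat$, the multiplicity of $Z^\circ$ in the special fibre is the sum of the contributions of these components, weighted by their multiplicities \cite[Lemma~A.2.7]{Ful}. By Proposition \ref{prop:MVproduct},
\[
n_Z(M'*M'')=\sum_{Z_1,Z_2}n_{Z_1}(M')\,n_{Z_2}(M'')\,c^Z_{Z_1Z_2}.
\]
This is the second equality.
\end{proof}

\section{The change of basis}\label{sec:main}

This section combines Theorem \ref{thm:fusion} with the results of Section \ref{sec:bases}. We prove the main theorem and then apply it to the cluster structure of $\C[N]$.

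\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\lambda$ be dominant, let $\mu\leq\lambda$, and let $\bR$ be an integral set of parameters of level $\lambda$. For every object $M$ of $\cO^\lambda_\mu(\bR)$, we have $\sfb(M)=\sfd(M)$. That is,
\[
\psi_\lambda\circ\CC=\gamma\circ\Theta_\cyc\quad\text{on }K_0(\cO^\lambda_\mu(\bR)).
\]
\end{theorem}

\begin{proof}
We first treat two special families of modules. For any integral set of parameters $\mathbf T$ of level $\lambda'$, the algebra $Y^{\lambda'}_{\lambda'}(\mathbf T)$ is $\C$. Its one-dimensional module $\C_{\mathbf T}$ has $\sfb=\sfd=1$.

Next, fix a reduced word for the longest element, with flag minors $\Delta_1,\dots,\Delta_\ell$. The space $\psi_{\varpi_{i_k}}\big(V(\varpi_{i_k})_{w_k\varpi_{i_k}}\big)$ is the line spanned by $\Delta_k$. By Lemma \ref{lem:minors} and Theorem \ref{thm:known}(2), there is a simple module $L_k$ of level $\varpi_{i_k}$ with $\sfd(L_k)=\Delta_k$, and $\sfb(L_k)$ is a multiple of $\Delta_k$. The numbers $\langle e_{j_1}\cdots e_{j_r},\Delta_k\rangle$ are non-negative by Theorem \ref{thm:known}(1), and they are not all zero. So $\Dbar(\Delta_k)$ is positive at $-\rho^\vee$, where $\rho^\vee$ takes the value $1$ on each simple root. Theorem \ref{thm:known}(3) now gives $\sfb(L_k)=\Delta_k$.

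By Theorem \ref{thm:fusion}, for every monomial $m$ in the $\Delta_k$ there is a highest weight module $M_m$, over some truncation with integral parameters, such that
\[
\sfb(M_m)=\sfd(M_m)=m.
\]

Now let $L$ be any simple object of $\cO^\lambda_\mu(\bR)$. By \eqref{eq:laurent}, there are monomials $m_0,\dots,m_r$ and scalars $c_j$ with
\[
\sfd(L)\,m_0=\textstyle\sum_{j=1}^rc_jm_j,
\]
where all terms have the same weight $-\tilde\nu$. Put $M_0=L*M_{m_0}$, and $M_j=M_{m_j}$ for $j\geq1$. Choose an integral set of parameters $\tilde\bR$, of some level $\tilde\lambda$, that contains the parameters of each $M_j$ as multisets. Fusing $M_j$ with a suitable $\C_{\mathbf T}$ changes neither $\sfb$ nor $\sfd$, and puts $M_j$ in $\cO^{\tilde\lambda}_{\tilde\lambda-\tilde\nu}(\tilde\bR)$.

In the complexified Grothendieck group of this one category, $\sfd$ kills $[M_0]-\sum_{j\geq1}c_j[M_j]$. By \eqref{eq:kernel}, so does $\sfb$. Theorem \ref{thm:fusion} then gives
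\[
\sfb(L)\,m_0=\textstyle\sum_{j=1}^rc_jm_j=\sfd(L)\,m_0.
\]
Since $\C[N]$ is a domain, $\sfb(L)=\sfd(L)$. The theorem follows by additivity.
\end{proof}

Let $\cO^\lambda_\mu(\bR)_\tp$ be the quotient of $\cO^\lambda_\mu(\bR)$ by the objects of Gelfand--Kirillov dimension less than $d$.

\begin{corollary}\label{cor:positive}\leavevmode
\begin{enumerate}
\item The transition matrix from the dual canonical basis to the MV basis is unitriangular with entries in $\Z_{\geq0}$. If $M$ is a simple object of some $\cO^\lambda_\mu(\bR)$ with $\Theta_\cyc M=L\neq0$, then
\[
d_L=\textstyle\sum_Zn_Z(M)\,b_Z.
\]
In particular, the multiplicities $n_Z(M)$ depend only on $L$, and not on $\lambda$ or $\bR$.
\item For all $\lambda$, $\mu$ and integral $\bR$, the map $\CC:K_0(\cO^\lambda_\mu(\bR)_\tp)\to\mathrm H_\tp\big((\Wb^\lambda_\mu)_-;\Z\big)$ is an isomorphism.
\end{enumerate}
\end{corollary}

\begin{proof}
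Every dual canonical basis element lies in some $\psi_\lambda(V(\lambda)_\mu)$. By Theorem \ref{thm:known}(2), it equals $\sfd(M)$ for a simple object $M$. So (1) follows from Theorem \ref{thm:main} and Lemma \ref{lem:triangular}. In the bases of simple objects and of MV cycles, the matrix of the map in (2) is the transition matrix on $\psi_\lambda(V(\lambda)_\mu)$. It is unitriangular with integer entries, hence invertible over $\Z$.
\end{proof}

\begin{remark}
It follows that $d_L$ belongs to the MV basis if and only if $\CC(M)$ has a single component. Since the two bases differ in type $D_4$ \cite[\S1.5]{BKK}, simple modules with reducible characteristic cycle do occur.
\end{remark}

\subsection{Cluster monomials}

By \cite{KKKO}, every cluster monomial of $\C[N]$ belongs to the dual canonical basis. Corollary \ref{cor:positive} therefore shows that it is a $\Z_{\geq0}$-linear combination of MV basis elements. This is enough to carry Lemma \ref{lem:minors} through mutations.

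\begin{theorem}\label{thm:cluster}
Every cluster monomial of $\C[N]$ belongs to the MV basis. Moreover, for every cluster $(x_1,\dots,x_\ell)$, every MV basis element lies in $\Z_{\geq0}[x_1^{\pm1},\dots,x_\ell^{\pm1}]$.
\end{theorem}

\begin{proof}
Call a cluster \emph{good} if all of its monomials belong to the MV basis. The initial cluster is good by Lemma \ref{lem:minors}.

Let $(x_1,\dots,x_\ell)$ be good. We first prove Laurent positivity in this cluster, by the argument of Hernandez and Leclerc \cite[\S2]{HL}. For an MV basis element $b$, \eqref{eq:laurent} provides a monomial $m$ such that $mb$ is a polynomial in the $x_j$. The expansion of this polynomial in monomials is its expansion in the MV basis. By Theorem \ref{thm:BKK}, the coefficients lie in $\Z_{\geq0}$.

It remains to show that a mutation of a good cluster is good. Let $x_kx_k'=m_++m_-$ be the exchange relation. Here $m_+$ and $m_-$ are coprime monomials in the $x_j$ with $j\neq k$. They are distinct, since otherwise $x_k$ would be a unit of the polynomial ring $\C[N]$. A monomial in the new cluster has the form
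\[
f=(x_k')^am=x_k^{-a}\,m\,(m_++m_-)^a,
\]
where $m$ is a monomial in the $x_j$ with $j\neq k$. Write $f=\sum_Zn_Zb_Z$ with $n_Z\in\Z_{\geq0}$, and fix $Z$ with $n_Z>0$.

All terms of this sum have non-negative Laurent expansions in the old cluster, so there is no cancellation. Every Laurent monomial of $b_Z$ therefore occurs in $f$. Hence, with $y=m_+/m_-$,
\[
b_Z=x_k^{-a}\,m\,m_-^a\,p(y)=f\cdot\frac{p(y)}{(1+y)^a}
\]
for a polynomial $p$ of degree at most $a$ with coefficients in $\Z_{\geq0}$.

By \eqref{eq:laurent} for the new cluster, $p(y)/(1+y)^a$ is a Laurent polynomial in the $x_j$ with $j\neq k$. The non-trivial Laurent monomial $y$ takes every non-zero value on the corresponding torus. So the rational function $p(y)/(1+y)^a$ has no pole at $y=-1$. This forces $p=c\,(1+y)^a$, where $c=p(0)$ is a positive integer. Thus $b_Z=cf$. Only one MV basis element can be proportional to $f$, so $n_Zc=1$ and $b_Z=f$.
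\end{proof}

\begin{corollary}
If $M$ is simple and $\sfd(M)$ is a cluster monomial, then $\CC(M)$ is a single MV cycle with multiplicity one. For $\mathrm{SL}_5$, the dual canonical basis and the MV basis coincide.
\end{corollary}

\begin{proof}
The first statement follows from Theorems \ref{thm:main} and \ref{thm:cluster}. For $\mathrm{SL}_5$, the cluster algebra $\C[N]$ has finite type \cite{BFZ}, so its cluster monomials span it.
\end{proof}

\begin{remark}
The MV basis is expected to be the theta basis of $\C[N]$ \cite[\S1.5]{BKK}. Theorem \ref{thm:cluster} establishes two consequences of that expectation, but the expectation itself is not proved here. We also make no claim outside finite simply-laced type.
\end{remark}

\appendix
\section{Specialization of filtered modules}

The following lemma is an instance of the standard principle that two specializations commute in a Grothendieck group.

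\begin{lemma}\label{lem:specialize}
Let $Y$ be a $\Z$-filtered algebra with $\gr Y$ commutative, and let $z\in Y^{\leq1}$ be central. Let $\cM=Yv$ be a cyclic module, filtered by $\cM^{\leq k}=Y^{\leq k}v$. Assume that $\cM^{\leq k}=0$ for $k<0$, that $z$ acts injectively on $\cM$, and that the ring $\cF=\gr\cM$ is noetherian. Let $\cF^\flat$ be the quotient of $\cF$ by its $z$-power torsion. Then
\[
[\gr(\cM/z\cM)]=[\cF^\flat/z\cF^\flat]
\]
in the Grothendieck group of finitely generated $\cF/z\cF$-modules.
\end{lemma}

\begin{proof}
Let $a$ be an endomorphism of a module $\cQ$. Put $K_j=\ker a^j$ and $K=\bigcup_jK_j$, and suppose that $K=K_n$ for some $n$. There is an exact sequence
\[
0\to K/aK\to\cQ/a\cQ\to(\cQ/K)/a(\cQ/K)\to0.
\]
The map $a^j$ induces an isomorphism
\[
K_{j+1}/(K_j+aK_{j+2})\simeq(K_1\cap a^j\cQ)/(K_1\cap a^{j+1}\cQ).
\]
So $K/aK$ and $K_1$ have finite filtrations with the same subquotients. Hence
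\begin{equation}\label{eq:euler}
[\cQ/a\cQ]-[K_1]=[(\cQ/K)/a(\cQ/K)].
\end{equation}
For $\cQ=\cF$ and $a=z$, this reads $[\cF/z\cF]-[\ker(z|_\cF)]=[\cF^\flat/z\cF^\flat]$.

Now let $\mathcal R=\bigoplus_k\cM^{\leq k}\hbar^k$ be the Rees module. Both $\hbar$ and $z\hbar$ act injectively on it. Take $\cQ=\mathcal R/(z\hbar)\mathcal R$ and $a=\hbar$. The snake lemma gives $\cQ/\hbar\cQ\simeq\cF/z\cF$ and $K_1\simeq\ker(z|_\cF)$. The quotient $\cQ/K$ is the Rees module of $\cM/z\cM$.

The images of the $K_j$ in $\cF/z\cF$ form an ascending chain of ideals, which stabilizes at some $n$. Thus $K=K_n+\hbar K$. Since the grading is bounded below, $K=K_n$. So \eqref{eq:euler} applies and gives $[\cF/z\cF]-[\ker(z|_\cF)]=[\gr(\cM/z\cM)]$. Comparing the two identities proves the lemma.
\end{proof}

\end{document}
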